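\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\acc}{\rightsquigarrow}

\begin{document}

\title{On the generic growth of the spectral norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement and discussion of the results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$.
Throughout the paper $M$ is symplectically aspherical, that is, $[\omega]$ and
$c_1$ vanish on $\pi_2(M)$. For a Hamiltonian $H:[0,1]\times M\to\R$ with flow
$\varphi_H^t$, let $c(H)$ be the spectral invariant of the fundamental
class.\footnote{See \cite{schwarz,oh,pr} for the construction. Coefficients
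are taken in $\Z_2$ or in $\mathbb{C}$; the choice plays no role.} The
spectral norm of $\varphi=\varphi_H^1\in\Ham(M,\omega)$ is
\[ \gamma(\varphi)=c(H)+c(\hat H),\qquad \hat H_t=-H_{1-t} \;. \]
It depends only on $\varphi$, and it is a conjugation invariant norm dominated
by Hofer's norm.

Our subject is the growth of the sequence $\gamma(\varphi^k)$ for a typical
$\varphi$. By the triangle inequality this growth is at most linear. The
sequence is bounded when $\varphi$ has displaceable support
(cf.\ \cite{ostrover}), or when $H$ vanishes on the codimension one skeleton of
a fine triangulation (cf.\ \cite{rigid}). Both conditions are of infinite
codimension. One is thus led to ask whether $\gamma(\varphi^k)$ grows linearly,
or is at least unbounded, for a generic $\varphi$.

Several facts point towards a positive answer. Hofer's norm grows linearly
along the flow of a $C^\infty$--generic autonomous Hamiltonian on $M$
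\cite[Sect.\ 6.3]{pr}; see \cite{kislev} for results on cyclic subgroups. On
surfaces of positive genus the same is true for $\gamma$. Indeed, a Morse
function with distinct critical values has non--contractible circles on two
different levels, and such circles are heavy (see \cite{ishikawa}). In
arbitrary dimension, \c{C}ineli, Ginzburg and G\"urel \cite{cgg} proved that
generically $\liminf\gamma(\varphi^k)>0$, and further lower bounds were found
by Alizadeh and Shelukhin \cite{as}. The problem of growth is raised in
\cite[Remark 1.2]{cgg}. The instance recorded there as open, for surfaces of
positive genus, is whether $\gamma(\varphi^k)$ must grow linearly or can be
bounded when $\varphi$ is strongly non--degenerate, i.e., when all its iterates
are non--degenerate.

We show that generic growth fails on every aspherical manifold of dimension at
least four.

\begin{thm}[Robust Boundedness Theorem]
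\label{main}
Assume that $\dim M\geq4$. For every $\epsilon>0$ there is a function
$F\in C^\infty(M)$ with the following properties:
\begin{itemize}
\item Every $H\in C^\infty(M)$ which is sufficiently $C^2$--close to $F$
satisfies $\gamma(\varphi_H^t)<\epsilon$ for all $t\in\R$.
\item There is a $C^1$--open set $\mathcal{U}\subset\Ham(M,\omega)$, containing
$\varphi_F^s$ for every $s>0$, such that $\gamma(\varphi^k)<\epsilon$ for all
$\varphi\in\mathcal{U}$ and all $k\in\Z$.
\end{itemize}
\end{thm}

Thus unbounded growth is not generic in any $C^r$--topology,
$1\leq r\leq\infty$. Strongly non--degenerate maps are $C^\infty$--dense
\cite{robinson}, so $\mathcal{U}$ contains such maps arbitrarily close to the
identity. For $\varphi\in\mathcal{U}$, no iterate displaces a symplectic ball
of capacity $\epsilon$ \cite{usher}, and all finite bars in the Floer barcodes
of all iterates are shorter than $\epsilon$ \cite{ks}. To our knowledge the
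theorem is new already for the standard four--torus. By the remark on surfaces
above, its first statement is false in dimension two.

The function $F$ comes from a covering property of $M$. To state it, define the
spectral capacity of an open set $U\subset M$ by
\[ \kappa(U)=\sup\{c(H)\mid H\in C^\infty(M),\ \supp H\subset U\} \;. \]
For a compact set $K$, let $\kappa(K)$ be the infimum of $\kappa(U)$ over all
open $U\supset K$.

\begin{thm}
\label{cross}
Assume that $\dim M\geq4$. For every $\epsilon>0$ there are compact sets
$X_+,X_-\subset M$ with $\kappa(M\setminus X_\pm)<\epsilon$ which intersect in
exactly one point $x_0$. In suitable Darboux coordinates centred at $x_0$ they
are given by $X_-=\{p=0\}$ and $X_+=\{q=0\}$.
\end{thm}

In the language of \cite{rigid}, both $X_+$ and $X_-$ are superheavy.

Here is the plan of the proofs. Hamiltonians which are non--negative on $X_+$
and non--positive on $X_-$ generate maps of small spectral norm. If $X_+$ and
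$X_-$ meet in a single point, these sign conditions survive a perturbation,
after a conjugation and the addition of a constant. This gives
Theorem~\ref{main} (see Section 2). With two intersection points the argument
would break down, since a perturbation changes the two critical values
independently.

For Theorem~\ref{cross}, we first show that adding the complement of a fine
Lagrangian grid to a compact set hardly changes its capacity (see Section 3).
This produces a set $X$ whose complement has small capacity, and which itself
has small capacity once finitely many Lagrangian discs are removed from it (see
Section 4). Finally, we merge these punctures into one by pressing the
corresponding sheets of $X$ together (see Section 5). The glued sheets have
singularities, namely open Whitney umbrellas. The main observation is that an
umbrella has the same effect on the capacity as a hole. It is proved by
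splitting a Hamiltonian into two Poisson commuting pieces, one of which has
tiny support. The merging step is where $n\geq2$ is needed.

Let us indicate the origin of the ideas involved. Decomposing a flow into
commuting flows and discarding a factor of bounded norm is the method of
Polterovich and Siburg \cite{ps}, who applied it to Hofer's norm on open
surfaces; for spectral invariants it underlies the theory of stems
\cite{rigid}. Section 3 combines stable displacement
\cite{obstacle,schlenk,gurel} with commutators as in Sikorav's trick
\cite{sikorav}. Lagrangian complexes with small complement go back to Biran
\cite{biran}; for products of planar grids see \cite{os}. The merging of
punctures is modelled on Lazarev's theorem \cite{lazarev} that a Weinstein
domain of dimension at least six is obtained from a flexible one by attaching a
single critical handle, although we use no $h$--principle. The open umbrella
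was studied by Givental \cite{givental}, and Lemma~\ref{umbrella} adapts the
way in which Colin, Ferrand and Pushkar \cite{cfp} use zigzags to give a
Legendrian curve positive momentum.

Some questions remain. On the standard torus, the maps for which
$\gamma(\varphi^k)$ grows linearly also form a non--empty open set. Is the
union of this set with the interior of the set of maps with bounded growth
dense? Further, we do not know whether there is a closed symplectic manifold,
necessarily not aspherical, on which Hofer's norm grows sublinearly for an open
set of Hamiltonians.

\section{Some properties of $\kappa$}

This section collects the basic facts on $\kappa$ and derives
Theorem~\ref{main} from Theorem~\ref{cross}. In Darboux coordinates our
conventions are $\omega=dp\wedge dq$, $\dot q=\partial_pH$,
$\dot p=-\partial_qH$.

We need spectral invariants on $M$, on a product $Y$ of two--spheres of equal
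area, and on $M\times Y$. All these manifolds are spherically monotone. The
following known properties are the only input from Floer theory.
\begin{enumerate}
\item[(S1)] $c(0)=0$, $c(H+a)=c(H)+a$ for $a\in\R$, and $c(H)\leq c(G)$ if
$H\leq G$.
\item[(S2)] $c(H+G)\leq c(H)+c(G)$ for Poisson commuting autonomous $H,G$.
\item[(S3)] $c(H\circ\psi)=c(H)$ for every Hamiltonian diffeomorphism $\psi$.
\item[(S4)] If $H,G$ are autonomous and $\varphi_G^1$ displaces $\supp H$, then
$c(H)\leq\max G-\min G$.
\item[(S5)] For functions $H$ on $M$ and $G$ on $Y$, the function
$(H\oplus G)(x,y)=H(x)+G(y)$ satisfies $c(H\oplus G)=c(H)+c(G)$.
\end{enumerate}
For (S1)--(S3) see \cite{schwarz,oh,rigid}, and for (S4) see \cite{usher}.
Property (S5) is the product formula \cite[Thm.\ 5.1]{rigid}.

Clearly $\kappa$ is monotone under inclusion and invariant under
$\Ham(M,\omega)$. For open $U$, the number $\kappa(U)$ is the supremum of
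$\kappa(K)$ over compact $K\subset U$. Given compact sets $K_j$ and $K$, we
write $K_j\acc K$ if every neighbourhood of $K$ contains $K_j$ for all large
$j$.

\begin{prop}
\label{limit}
If $K_j\acc K$ then $\limsup\kappa(K_j)\leq\kappa(K)$. If $\psi_j(K)\acc K'$
for some $\psi_j\in\Ham(M,\omega)$, then $\kappa(K)\leq\kappa(K')$ and
$\kappa(M\setminus K')\leq\kappa(M\setminus K)$.
\end{prop}

\begin{proof}
The first two inequalities follow from the definition and from invariance. For
the third, note that a compact subset of $M\setminus K'$ lies in
$\psi_j(M\setminus K)$ for large $j$.
\end{proof}

\begin{prop}
\label{sign}
If $X$ is compact and $H_t\leq0$ on $X$ for all $t$, then
$c(H)\leq\kappa(M\setminus X)$.
\end{prop}

\begin{proof}
For $\eta>0$, the Hamiltonian $H-\eta$ is bounded above by an autonomous one
supported in $M\setminus X$. Apply (S1) and let $\eta\to0$.
\end{proof}

The next statement is our tool for cutting a set into commuting pieces.

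\begin{prop}
\label{cut}
Let $K$ be compact, let $G\geq0$ be a smooth function on $M$, and put
$\Sigma=\supp dG$. Let $J$ be a smooth function defined near $\Sigma$ which
Poisson commutes with $G$ and satisfies $J>1$ on $K\cap\Sigma$. Then
\[ \kappa(K)\leq\kappa(\supp G)+\kappa(K'),\qquad
K'=(K\cap\{G=0\})\cup(\Sigma\cap\{J\geq1\}) \;. \]
\end{prop}

\begin{proof}
Fix an open set $U\supset K'$. Take a compact neighbourhood $N$ of $\Sigma$ in
the domain of $J$, so small that $N\cap\{J\geq1\}\subset U$ and $J>1$ on
$K\cap N$. Choose smooth functions as follows: $\beta:M\to[0,1]$ is supported
in $N$ and equals $1$ near $\Sigma$; $\xi\geq0$ is supported in $U$ and
positive on $K\cap\{G=0\}$; and $\rho:\R\to[0,\infty)$ vanishes exactly on
$(-\infty,1]$. Set
\[ G'=\beta\,\rho(J)+(1-\beta)\,\xi \;. \]
Then $G'$ is supported in $U$. It commutes with $G$, because $G'=\rho(J)$ near
$\Sigma$ and $dG=0$ off $\Sigma$. The open set $\{G+G'>0\}$ contains $K$. Any
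function $H$ supported in this set satisfies $H\leq T(G+G')$ for some $T>0$.
By (S1) and (S2),
\[ c(H)\leq c(TG)+c(TG')\leq\kappa(\supp G)+\kappa(U) \;. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $X_\pm$ from Theorem~\ref{cross} with $\epsilon/2$ in place of $\epsilon$.
Call a Hamiltonian $H$ \textit{adapted} if $H_t\leq0$ on $X_-$ and $H_t\geq0$
on $X_+$ for all $t$. For such $H$, Proposition~\ref{sign} gives
\[ \gamma(\varphi_H^1)=c(H)+c(\hat H)\leq
\kappa(M\setminus X_-)+\kappa(M\setminus X_+)<\epsilon \;. \]
Adapted Hamiltonians are closed under multiplication by positive constants,
monotone time changes and concatenation. Since $\gamma$ is invariant under
conjugation and inversion, it is enough to show that the Hamiltonians and maps
in the theorem are, up to conjugation and additive constants, adapted or
generated by adapted Hamiltonians.

Choose a function $F$ which equals $|p|^2-|q|^2$ near $x_0$, is negative on
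$X_-\setminus\{x_0\}$ and positive on $X_+\setminus\{x_0\}$. Write $d$ for the
Riemannian distance to $x_0$. There is $a>0$ such that
\begin{equation}
\label{margin}
F\leq-a\,d^2\ \text{ on }X_-\;,\qquad F\geq a\,d^2\ \text{ on }X_+\;.
\end{equation}
A function $H$ which is $C^2$--close to $F$ has a critical point $x$ close to
$x_0$. Let $\tau$ be a $C^\infty$--small Hamiltonian diffeomorphism with
$\tau(x_0)=x$, obtained by cutting off a translation. The function
$H\circ\tau-H(x)-F$ is $C^2$--small and vanishes at $x_0$ together with its
differential. Its absolute value is therefore at most $a\,d^2$, and
$H\circ\tau-H(x)$ is adapted. This proves the first statement.

Now fix $s>0$ and let $\varphi$ be $C^1$--close to $\varphi_F^s$. The fixed
point $x_0$ of $\varphi_F^s$ is hyperbolic, so it persists. Conjugating by some
$\tau$ as before, we may assume that $\varphi=\varphi_F^s\circ\psi$, where
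$\psi$ is Hamiltonian, $C^1$--close to the identity, and fixes $x_0$. In a
Weinstein neighbourhood of the diagonal, the graph of $\psi$ is the graph of a
$C^1$--small closed $1$--form which vanishes at $x_0$. Its cohomology class
lies in the flux group, which is discrete \cite{ono}. So the form equals $dS$,
and we normalize $S(x_0)=0$.

The graphs of $t\,dS$ define a path from the identity to $\psi$. By the
Hamilton--Jacobi equation this path is generated by
$E_t=\pm S\circ\theta_t$, where the diffeomorphisms $\theta_t$ are
$C^1$--close to the identity and fix $x_0$. Hence $|E_t|\leq\eta\,d^2$, with
$\eta\to0$ as $\varphi\to\varphi_F^s$. The map $\varphi$ is generated by
$sF+E_t\circ\varphi_F^{-st}$. Since
$d\circ\varphi_F^{-st}\leq\mathrm{const}\cdot d$ for $t\in[0,1]$, it follows
from \eqref{margin} that this Hamiltonian is adapted when $\eta$ is small. We
take for $\mathcal{U}$ the union over $s>0$ of the neighbourhoods so obtained.
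\end{proof}

\section{Complements of Lagrangian grids}

Write points of $\R^{2n}$ as $(z_1,\dots,z_n)$ with $z_j=(q_j,p_j)$, and let
\[ \Gamma_\delta=\{(q,p)\in\R^2\mid q\in\delta\Z\text{ or }p\in\delta\Z\} \;. \]
A \textit{$\delta$--grid} is a translate of
$\Gamma_\delta\times\dots\times\Gamma_\delta\subset\R^{2n}$. A \textit{cube} in
$M$ is the subset $[-s,s]^{2n}$ of a Darboux chart $(-3s,3s)^{2n}$. The aim of
this section is the following estimate.

\begin{thm}
\label{grid}
Let $K\subset M$ be compact, $C$ a cube, and $\eta>0$. If $\delta$ is small
enough, then
\[ \kappa(K\cup Z)\leq\kappa(K)+\eta \]
for every $\delta$--grid $\Lambda$ and every compact set
$Z\subset C\setminus\Lambda$.
\end{thm}

It is essential that $\delta$ does not depend on $Z$. Call a compact set
\textit{thin} if near each of its points it is contained in $\{z_1=0\}$ for some
Darboux chart. For example, a compact subset of a hypersurface in a Lagrangian
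submanifold is thin. A thin set is a finite union of compact pieces, each of
which lies in a cube and misses some $\delta$--grid for every $\delta$. Hence
Theorem~\ref{grid} implies
\begin{equation}
\label{thin}
\kappa(K\cup Z)=\kappa(K)\qquad\text{for $K$ compact and $Z$ thin.}
\end{equation}
In particular, thin sets have capacity zero.

The proof rests on a model with uniform bounds. Let $(\theta,I)$ be the
standard coordinates on $T^*S^1$, where $S^1=\R/\Z$.

\begin{lemma}
\label{domino}
Let $\Pi=(0,\delta)\times(-\delta,\delta)$, and let
$A\subset\Pi\setminus\{p=0\}$ be compact. There is a time--dependent
Hamiltonian $k$ with compact support in $\Pi\times\{|I|<10\delta^2\}$ and with
$|k|\leq15\delta^2$, whose time--one map sends $A\times\{I=0\}$ into
$\{I\neq0\}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{grid}]
We proceed in three steps.

1) Compactify the annulus $\{|I|<10\delta^2\}$ to a sphere of area
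$20\delta^2$. Let $Y$ be the product of $n$ such spheres, with points
$(y_1,\dots,y_n)$, and let $L\subset Y$ be the product of the equators. A
function $\sigma$ supported in $Y\setminus L$ is bounded above by a sum of $2n$
commuting functions, each depending on a single $y_j$ and supported in an open
hemisphere. A half--turn displaces an open hemisphere, and its Hamiltonian has
oscillation $10\delta^2$. So (S1), (S2) and (S4) give
$c(\sigma)\leq20n\delta^2$. Since $c(\sigma)+c(-\sigma)\geq0$, we get
\begin{equation}
\label{stem}
|c(\sigma)|\leq20n\delta^2\qquad\text{whenever }
\supp\sigma\subset Y\setminus L \;.
\end{equation}

2) Write $\Lambda=\Gamma^1\times\dots\times\Gamma^n$. By compactness, there are
compact sets $A_j\subset[-s,s]^2\setminus\Gamma^j$ such that every $z\in Z$ has
$z_j\in A_j$ for some $j$. Tile the $j$--th plane by translates of $\Pi$, each
made of two squares of $\Gamma^j$, and keep the tiles which meet $[-s,s]^2$.
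For small $\delta$ they lie in $(-2s,2s)^2$. Let $k^j(z_j,y_j)$ be the sum over
these tiles of the Hamiltonians which Lemma~\ref{domino} provides for $A_j$.

Fix a cut--off function $\beta_j$ of the variables $z_i$, $i\neq j$, which is
supported in $(-3s,3s)^{2n-2}$, equals $1$ on $[-2s,2s]^{2n-2}$, and does not
depend on $\delta$. Let $\Phi_j$ be the time--one map of $\beta_jk^j$ on
$M\times Y$. It keeps $z_j$ in its tile (or fixed), and moves the other $z_i$
by at most $15\delta^2\max|\nabla\beta_j|$. Over $(-2s,2s)^{2n}$ it acts on
$(z_j,y_j)$ alone, by the time--one map of $k^j$. Consequently the composition
$\Phi=\Phi_1\circ\dots\circ\Phi_n$ has two properties:
\begin{itemize}
\item it moves the $M$--component of each point by $O(\delta)$, uniformly in
$\Lambda$ and $Z$;
\item $\Phi(Z\times L)\subset M\times(Y\setminus L)$.
\end{itemize}

3) Choose an open $U\supset K$ with $\kappa(U)\leq\kappa(K)+\eta/2$, and a
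function $\chi\geq0$ supported in $U$ and equal to $1$ on an open set
$U'\supset K$. Let $\delta$ be so small that $40n\delta^2\leq\eta/2$ and
$\Phi(K\times Y)\subset U'\times Y$. Then $\Phi$ maps $(K\cup Z)\times L$ into
the open set $(U'\times Y)\cup(M\times(Y\setminus L))$. It does the same to
$N\times N'$ for some compact neighbourhoods $N$ of $K\cup Z$ and $N'$ of $L$.
Hence there are functions $\sigma,\sigma'\geq0$ supported in $Y\setminus L$
such that $\chi\oplus\sigma\geq1$ on $\Phi(N\times N')$, and $\sigma'\geq1$
outside $N'$.

Let $H$ be supported in $N$ and put $T=\max|H|$. Then
\[ H\oplus(-T\sigma')\leq(T\chi\oplus T\sigma)\circ\Phi \;. \]
Indeed, on $N\times N'$ the left side is at most $T$ and the right side is at
least $T$, while elsewhere the left side is non--positive. By (S1), (S3), (S5)
and \eqref{stem},
\[ c(H)\leq c(T\chi)+40n\delta^2\leq\kappa(K)+\eta \;. \qedhere \]
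\end{proof}

\begin{proof}[Proof of Lemma~\ref{domino}]
By scaling we may take $\delta=1$. A symplectomorphism of the form
$(q,p)\mapsto(a(q),p/a'(q))$ identifies $\Pi$ with the open round disc of area
$2$, and $\{p=0\}$ with a diameter. Let $D$ be a smaller concentric open disc
containing $A$. Cut off the Hamiltonian $1-\pi|z|^2/2$ outside $D$ and
reparametrize time. This gives a compactly supported isotopy $h_\theta$,
$\theta\in[0,1]$, which is stationary near $\theta=0$ and $\theta=1$, has
Hamiltonian bounded by $2$ in absolute value, and satisfies $h_1(z)=-z$ on $D$.

Choose a function $0\leq G\leq5$, supported in the open upper half of $D$ and
equal to $5$ on the upper half of $A\cup(-A)$. Put
$\tilde G=G-G\circ h_1^{-1}$. Then $|\tilde G|\leq5$, with equality on $A$. For
$r,\theta\in[0,1]$ define
\[ \psi^r_\theta=\varphi_G^r\,h_\theta\,\varphi_G^{-r}\,h_\theta^{-1}\;,\qquad
\lambda^r_\theta=(\psi^r_\theta)^{-1}\,\varphi_{\tilde G}^{r\theta} \;. \]
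The functions $G$ and $G\circ h_1^{-1}$ have disjoint supports, so
$\psi^r_1=\varphi_{\tilde G}^r$. Thus $\lambda_\theta^r$ equals
$\varphi_{\tilde G}^{r\theta}$ near $\theta=0$ and
$\varphi_{\tilde G}^{r(\theta-1)}$ near $\theta=1$. It is therefore a smooth
loop in $\theta\in S^1$, and it is the constant loop for $r=0$.

Let $E^r_\theta$ be the compactly supported Hamiltonian of this loop. The
Hamiltonian of $\theta\mapsto\psi_\theta^r$ is bounded by $4$, so the
composition formula gives
\begin{equation}
\label{momentum}
|E^r_\theta(\lambda^r_\theta z)-r\tilde G(z)|\leq4 \;.
\end{equation}
For fixed $\theta$, the path $r\mapsto\lambda^r_\theta$ is a product of three
flows whose Hamiltonians are bounded by $5$. So its compactly supported
Hamiltonian $k_r(z,\theta)$ is bounded by $15$. The standard identity for
two--parameter families reads
$\partial_r\big(E^r_\theta(\lambda^r_\theta z)\big)
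=(\partial_\theta k_r)(\lambda^r_\theta z,\theta)$. It shows that $k_r$, viewed
as a Hamiltonian on $\Pi\times T^*S^1$ with time $r$, generates the maps
\[ (z,\theta,I)\mapsto
\big(\lambda^r_\theta z,\ \theta,\ I-E^r_\theta(\lambda^r_\theta z)\big) \;. \]
By \eqref{momentum}, orbits starting on $\{I=0\}$ stay in $\{|I|\leq9\}$, and
those starting on $A\times\{I=0\}$ end in $\{|I|\geq1\}$. It remains to cut off
$k$ in the region $9<|I|<10$.
\end{proof}

\section{Puncturing Lagrangian sheets}

Here we prove a version of Theorem~\ref{cross} with finitely many punctures,
and explain why it suffices to reduce their number to one. We say that a point
$x$ of a compact set $K$ is \textit{flat} if $K=\{p=0\}$ in some Darboux chart
centred at $x$. The flat points form a Lagrangian submanifold which is open in
$K$. The first lemma says that the size of a hole in this submanifold does not
matter.

\begin{lemma}
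\label{erase}
Let $W\subset K$ be a connected, relatively open set of flat points, and let
$W'\subset W$ be non--empty and open. Then
$\kappa(K\setminus W')=\kappa(K\setminus W)$.
\end{lemma}

\begin{proof}
Take finitely many closed $n$--simplices $\Delta_1,\dots,\Delta_m$ of a smooth
triangulation of $W$, and smooth closed discs
$D_i\subset\operatorname{int}\Delta_i$. A compactly supported isotopy of $W$
carries all $D_i$ into $W'$. Cutting off its cotangent lift in a thin Weinstein
neighbourhood, we extend it to a Hamiltonian isotopy which preserves $K$. Thus
a Hamiltonian image of $K\setminus W'$ lies in $K\setminus\bigcup D_i$. Let the
discs exhaust the open simplices. Proposition~\ref{limit} yields
\[ \kappa(K\setminus W')\leq
\kappa\big(K\setminus\textstyle\bigcup\operatorname{int}\Delta_i\big) \;. \]
The set on the right is the union of the $(n-1)$--dimensional faces of the
$\Delta_i$ and of $K\setminus O$, where $O$ is the interior of
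$\bigcup\Delta_i$ in $K$. The faces are thin, so
$\kappa(K\setminus W')\leq\kappa(K\setminus O)$ by \eqref{thin}. Now let $O$
exhaust $W$ and apply Proposition~\ref{limit} once more. The opposite
inequality is trivial.
\end{proof}

We shall use the following estimate twice. Let $\nu$ be a compactly supported
vector field on a Euclidean space such that $\langle D\nu\,w,w\rangle\geq-b|w|^2$
for all vectors $w$. The flow of the Hamiltonian $\langle p,\nu(q)\rangle$
covers the flow of $\nu$ and satisfies $\dot p=-(D\nu)^Tp$. Hence
\begin{equation}
\label{stretch}
|p(t)|\leq e^{bt}\,|p(0)|\qquad\text{for }t\geq0 \;.
\end{equation}

\begin{lemma}
\label{pinhole}
Suppose that in a Darboux chart $\{|q|<2r,\ |p|<2r\}$ the compact set $K$
coincides with the disc $W=\{p=0\}$. Put $V=\{q=0,\ |p|\leq r\}$. If
$K_j\acc K$ and $K_j\cap V=\emptyset$ for all $j$, then
$\limsup\kappa(K_j)\leq\kappa(K\setminus W)$.
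\end{lemma}

\begin{proof}
On the compact set $K_j\cap\{|q|\leq r,\ |p|\leq r\}$ we have $|q|\geq\rho_j$
for some $\rho_j>0$, and the maximum of $|p|$ on this set tends to $0$. Let
$f_j$ be a smooth convex function with $|\nabla f_j|\leq1$ and $f_j(q)=|q|$ for
$|q|\geq\rho_j$. Fix a function $0\leq\beta\leq1$ supported in $\{|q|<r\}$ and
equal to $1$ on $\{|q|\leq r/2\}$. The fields $\nu_j=\beta\,\nabla f_j$ satisfy
the hypothesis of \eqref{stretch} with $b=\max|\nabla\beta|$, which is
independent of $j$.

Cut off $\langle p,\nu_j\rangle$ in the region $r/2<|p|<r$, and let $\psi_j$ be
its time--$r/2$ map. By \eqref{stretch}, for large $j$ the points of $K_j$
which move do not see the cut--off, and their momenta tend to $0$ uniformly.
Along their orbits $|q|$ never decreases, and it grows with unit speed while
$|q|\leq r/2$. Therefore $\psi_j(K_j)\acc K\setminus W'$, where
$W'=\{|q|<r/2,\ p=0\}$. We conclude by Proposition~\ref{limit} and
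Lemma~\ref{erase}.
\end{proof}

Let $X$ be compact and let $P$ be a non--empty finite set of flat points of
$X$. We call the pair $(X,P)$ \textit{admissible} if $P$ lies in a connected
open set $B\subset M$ such that $X\cap B$ is covered by finitely many
submanifolds of dimension at most $n$. Choose disjoint, connected, relatively
open sets of flat points $W_x\ni x$ for $x\in P$, and define
\[ \kappa(X,P)=\kappa\big(X\setminus\textstyle\bigcup_{x\in P}W_x\big) \;. \]
By Lemma~\ref{erase} this number does not depend on the choice of the $W_x$.

\begin{prop}
\label{finite}
For every $\epsilon>0$ there is an admissible pair $(X,P)$ with
$\kappa(M\setminus X)<\epsilon$ and $\kappa(X,P)<\epsilon$.
\end{prop}

\begin{proof}
In any cube, let $\Lambda$ be a $\delta$--grid and $\Lambda^*$ its translate by
$(\delta/2,\dots,\delta/2)$. The set $\Lambda\cap\Lambda^*$ is discrete. Its
points are products of midpoints of edges, so $\Lambda$ is a Lagrangian plane
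near each of them.

Cover $M$ by cubes $C_1,\dots,C_m$, and fix an open round ball $B_0$ whose
closure lies in the interior of $C_1$. We claim that for each $i=0,\dots,m$
there are open sets $O_\pm$ with $\kappa(\cl O_\pm)<\epsilon$, and a
Hamiltonian image $B$ of $B_0$, such that
\[ C_1\cup\dots\cup C_i\subset O_+\cup O_-\cup B \;. \]
For $i=0$ take $O_\pm=\emptyset$. Assume the claim for some $i<m$. The
inclusion remains true if $B$ is replaced by a slightly smaller closed
concentric ball $B'$. Choose $\delta$ so that Theorem~\ref{grid} applies to the
cube $C_{i+1}$ and to both sets $\cl O_\pm$, with
$\eta<\epsilon-\kappa(\cl O_\pm)$. Since $M\setminus B'$ is connected, some
Hamiltonian diffeomorphism $\psi$ supported in $M\setminus B'$ maps the finite
set $\Lambda\cap\Lambda^*\cap C_{i+1}$ into $B$. Replace $B$ by $\psi^{-1}(B)$,
which still contains $B'$. Now $C_{i+1}\setminus B=Z_+\cup Z_-$, with compact
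sets $Z_+$ missing $\Lambda$ and $Z_-$ missing $\Lambda^*$. Small
neighbourhoods of $\cl O_\pm\cup Z_\pm$ serve as the new $O_\pm$, and the claim
follows.

Take $i=m$. After a Hamiltonian diffeomorphism we have $B=B_0$, and
$M=O_+\cup O_-\cup B'$ for a closed concentric ball $B'\subset B$. Choose
$\delta$ as before, now for the cube $C_1$, and so small that
$P=\Lambda\cap\Lambda^*\cap B'$ is non--empty. Enlarging $B'$ slightly, we
arrange that $P$ misses $\partial B'$. Define
\[ X=\big(M\setminus(O_-\cup(B\setminus\Lambda))\big)\cup(\Lambda\cap B') \;. \]
Then $X\cap B\subset\Lambda$ and $X\cap B'=\Lambda\cap B'$, so $(X,P)$ is
admissible. Every compact subset of $M\setminus X$ is contained in
$\cl O_-\cup Z$ for a compact $Z\subset C_1\setminus\Lambda$. Hence
$\kappa(M\setminus X)\leq\kappa(\cl O_-)+\eta<\epsilon$. Further,
$X\subset O_+\cup(\Lambda\cap B')$. So $X\setminus\bigcup W_x$ is contained in
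$\cl O_+\cup Z$ for a compact $Z\subset C_1\setminus\Lambda^*$, and
$\kappa(X,P)<\epsilon$.
\end{proof}

\begin{prop}
\label{single}
If the pair in Proposition~\ref{finite} can be chosen with $P=\{x_0\}$, then
the conclusion of Theorem~\ref{cross} holds.
\end{prop}

\begin{proof}
Take a chart at $x_0$ and the disc $V$ as in Lemma~\ref{pinhole}, with $K=X$.
There is an open neighbourhood $N$ of $X$ with $\kappa(N\setminus V)<\epsilon$.
Otherwise we could find compact sets $K_j\acc X$ missing $V$ with
$\kappa(K_j)\geq\epsilon-1/j$, which contradicts the lemma because
$\kappa(X,P)<\epsilon$. Put $X_-=X$ and $X_+=(M\setminus N)\cup V$.
\end{proof}

\section{Merging punctures via open umbrellas}

It remains to establish the following statement.

\begin{thm}
\label{merge}
Let $n\geq2$, and let $(X,P)$ be an admissible pair with $|P|\geq2$. There is
an admissible pair $(X',P')$ with $|P'|=|P|-1$ such that
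\[ \kappa(M\setminus X')\leq\kappa(M\setminus X)\qquad\text{and}\qquad
\kappa(X',P')\leq\kappa(X,P) \;. \]
\end{thm}

Applying it repeatedly to the pair from Proposition~\ref{finite}, and then
using Proposition~\ref{single}, we obtain Theorem~\ref{cross} and hence
Theorem~\ref{main}.

The open Whitney umbrella is the subset
\[ \Upsilon=\{(x,y,p_x,p_y)=(t^2,\ y,\ \tfrac32ty,\ t^3)\mid t,y\in\R\}
\subset T^*\R^2 \;. \]
We shall look at it in the linear symplectic coordinates $u=y-x$,
$v=p_x+p_y$, $p_u=p_y$, $p_v=-x$, in which
\begin{equation}
\label{pleat}
\Upsilon=\{(u,v,p_u,p_v)=(u,\ \tfrac32ut+\tfrac52t^3,\ t^3,\ -t^2)
\mid u,t\in\R\} \;.
\end{equation}
The projection of $\Upsilon$ to the $(u,v)$--plane is proper, and the only
point of $\Upsilon$ with $u=v=0$ is the origin. Over the half--plane $\{u>0\}$
the umbrella is the graph of $df$ for a smooth function $f$, and $df\to0$ as
$(u,v)\to0$.

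\begin{lemma}
\label{umbrella}
There are Poisson commuting smooth functions $G$ and $J$ on $\R^4$ such that
$G\geq0$ has compact support, $G(0)>0$, $J=0$ on $\{u=v=0\}$, and $J>1$ on
$\Upsilon\cap\supp dG$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{merge}]
Pick distinct points $x_+,x_-\in P$. The construction has five steps.

1) \textit{Two parallel sheets.} Let $b:\R\to[0,1]$ be a non--decreasing
function which vanishes on $(-\infty,0]$, is smooth on $(0,\infty)$, equals
$x^{3/2}$ on $[0,1/2]$, and equals $1$ on $[1,\infty)$. Consider the
$C^1$--function
\[ g(q)=q_n\,b(|q|^2-1) \]
on $\R^n$, and fix $R>\max|dg|+2$.

Take charts at $x_\pm$ as in the definition of a flat point. Translate them so
that $x_\pm=(0,\pm e_n)$ and $X=\{p=\pm e_n\}$ near $x_\pm$. Since $n+1<2n$,
general position provides an embedded arc $\alpha:[-R,R]\to B$ which meets $X$
only at $\alpha(\pm1)=x_\pm$, and is given by $\alpha(s)=(0,se_n)$ in these
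charts for $s$ near $\pm1$. The symplectic frames in which
$\partial/\partial p_n$ is a prescribed non--zero vector form a connected set.
So the two coordinate frames extend along $\alpha$, and by the relative Moser
argument the germs of the two charts extend to a Darboux chart on a
neighbourhood of the segment $\{(0,se_n)\mid|s|\leq R\}$. Precompose this chart
with the map
\[ (q',q_n,p',p_n)\mapsto(\tau q',\tau^2q_n,\tau p',p_n),\qquad
q',p'\in\R^{n-1}, \]
where $\tau>0$ is small. We obtain a box $\{|q|<R,\ |p|<R\}$ in $B$, away from
the other points of $P$, in which $X=\{p=e_n\}\cup\{p=-e_n\}$. In this box
$\omega=\tau^2\,dp\wedge dq$. The constant factor is irrelevant in what
follows.

2) \textit{Pressing the sheets together.} Let $X'$ be the set obtained from $X$
by replacing the two sheets with the graphs of $dg$ and $-dg$. Nothing changes
for $|q|\geq\sqrt2$. Over $\{|q|<1\}$ both graphs coincide with the disc
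$D=\{|q|<1,\ p=0\}$. Let $P'$ be obtained from $P$ by replacing $x_+$ and $x_-$
with the centre of $D$. The pair $(X',P')$ is admissible.

Approximate $b$ in the $C^1$--sense by smooth, positive, non--decreasing
functions $b_j$ equal to $1$ on $[1,\infty)$, and put
$g_j=q_n\,b_j(|q|^2-1)$. Then $\partial g_j/\partial q_n=b_j+2q_n^2b_j'>0$. So
for every $t\in[0,1]$ the graphs of $\pm d((1-t)q_n+tg_j)$ are disjoint. The
functions $\pm(q_n-g_j)$, cut off near the respective moving graphs, generate
this motion by a Hamiltonian isotopy supported in the box. Its time--one map
$\psi_j$ satisfies $\psi_j(X)\acc X'$. Proposition~\ref{limit} gives
$\kappa(M\setminus X')\leq\kappa(M\setminus X)$.

3) \textit{The glued sheets.} Remove from $X'$ the disc $D$ and small discs
around the other points of $P'$. Call the resulting compact set $K$, so that
$\kappa(K)=\kappa(X',P')$. Let $K_0$ be obtained from $K$ by removing also the
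part of the box with $|q|<2$. Then $\kappa(K_0)=\kappa(X,P)$.

The set $K\setminus K_0$ consists of two annuli glued along $\partial D$. Near
$\partial D$ it is parametrized injectively by
\[ q=\sqrt{1+t^2}\;w,\qquad p=t^3e_n+3t\,q_n\,q,\qquad
w\in S^{n-1},\ |t|\text{ small}. \]
This map is an immersion except where $t=w_n=0$. Put
$Z=\{|q|=1,\ q_n=0,\ p=0\}$. It follows that $W=K\setminus(K_0\cup Z)$ consists
of flat points of $K$. It is connected, being the complement of a codimension
two submanifold in $S^{n-1}\times\R$. The sphere $Z$ is thin, so by
\eqref{thin} we have $\kappa(K\setminus W)=\kappa(K_0)$. Our task is therefore
to show that
\begin{equation}
\label{goal}
\kappa(K)\leq\kappa(K\setminus W) \;.
\end{equation}

4) \textit{Making a hole.} Near $Z$ use the base coordinates $x=|q|^2-1$,
$y=q_n$ and $\vartheta=q'/|q'|\in S^{n-2}$. (For $n=2$ the sphere $S^{n-2}$
consists of two points, and $p_\vartheta$ is to be omitted.) In these
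coordinates $g=yx^{3/2}$ for $x\geq0$. Thus a neighbourhood $N$ of $Z$ is
identified with a neighbourhood of $\{0\}\times S^{n-2}$ in
$\R^4\times T^*S^{n-2}$, in such a way that $K$ corresponds to
$\Upsilon\times S^{n-2}$. We pass to the coordinates \eqref{pleat} on $\R^4$.

For $r>0$, the dilation
$A_r(u,v,p_u,p_v)=(r^2u,r^3v,r^3p_u,r^2p_v)$ multiplies the symplectic form by
$r^5$ and preserves both $\Upsilon$ and $\{u=v=0\}$. Take $G$ and $J$ from
Lemma~\ref{umbrella}, and a compactly supported function $\chi\geq0$ on $\R$
equal to $1$ near $0$. Set
\[ G_r=(G\circ A_r^{-1})\cdot\chi(|p_\vartheta|/r),\qquad
J_r=J\circ A_r^{-1} \;. \]
As $r\to0$ we have $\supp G_r\acc Z$, and hence $\kappa(\supp G_r)\to0$.
Proposition~\ref{cut} applies to $K$, $G_r$ and $J_r$. It gives compact sets
$K_r\subset K\cup\supp G_r$ with
\begin{equation}
\label{aftercut}
\kappa(K)\leq\liminf_{r\to0}\kappa(K_r) \;.
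\end{equation}
The set $K_r$ misses $N\cap\{u=v=0\}$. Indeed, $J_r$ vanishes there, and the
only points of $K$ there are those of $Z$, where $G_r>0$.

5) \textit{Moving the hole to a flat point.} On $\{u>0\}$ replace $(p_u,p_v)$
by $\pi=(p_u,p_v)-df$. This is a symplectic change of coordinates, after which
$K=\{\pi=0,\ p_\vartheta=0\}$. Fix $s>0$ so small that the set
\[ N_1=\{0<u\leq2s,\ |v|\leq2s,\ |\pi|\leq2s,\ |p_\vartheta|\leq2s\} \]
has compact closure in $N$. Since $\supp G_r\acc Z$ and $df\to0$ at the origin,
the supremum of $|\pi|+|p_\vartheta|$ on $K_r\cap N_1$ tends to $0$ with $r$.
By Step 4 and compactness, there is $u_r\in(0,s)$ such that no point of
$K_r\cap N_1$ lies over $(u,v)=(u_r,0)$.

Let $\sigma_r(u)$ be a smooth non--decreasing function equal to $0$ for
$u\leq u_r/2$ and to $1$ for $u\geq u_r$. Fix a function $0\leq\beta\leq1$
supported in $(-2s,2s)^2$ and equal to $1$ on $[-s,s]^2$. The vector fields
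\[ \nu_r=\sigma_r(u)\,\beta(u,v)\,\partial/\partial u \]
satisfy the hypothesis of \eqref{stretch} with the constant
$\max|\nabla\beta|$, because $\sigma_r'\beta\geq0$. The flow of $\nu_r$ takes
$(u_r,0)$ to $(s,0)$ in time $s-u_r$. Cut off the Hamiltonian
$\langle\pi,\nu_r\rangle$ where $|\pi|$ or $|p_\vartheta|$ lies between $s$ and
$2s$, so that it is compactly supported in the interior of $N_1$. Let $K_r'$ be
the image of $K_r$ under its flow at time $s-u_r$.

By \eqref{stretch}, for small $r$ the points of $K_r\cap N_1$ do not see the
cut--off, and their momenta $\pi,p_\vartheta$ stay uniformly small. Hence
$K_r'\acc K$ as $r\to0$, and no point of $K_r'\cap N_1$ lies over $(s,0)$. We
may now apply Lemma~\ref{pinhole} at a point of $W$ over $(s,0)$, in a small
chart with base coordinates $(u-s,v,\vartheta)$. Together with
Lemma~\ref{erase} it gives
\[ \limsup_{r\to0}\kappa(K_r)=\limsup_{r\to0}\kappa(K_r')
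\leq\kappa(K\setminus W) \;. \]
In view of \eqref{aftercut}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{umbrella}]
The projection $(u,t)\mapsto(u,v)$ in \eqref{pleat} is a diffeomorphism over
the complement of the cusped sector
$\{u\leq0,\ |v|\leq5\,(|u|/5)^{3/2}\}$. Let $\ell:\R/2\pi\Z\to\R^2$ parametrize
clockwise the boundary of the rectangle $[-5,5]\times[-7,7]$ with slightly
rounded corners. This curve meets the sector in the segment
$\{u=-5,\ |v|\leq5\}$, which it traverses upwards. Its preimage $\tilde\ell$ in
the $(u,t)$--plane is a closed curve. The form $p_u\,du+p_v\,dv$ pulls back to
$-d(\tfrac12ut^3+\tfrac32t^5)$, so its integral over $\tilde\ell$ vanishes.

Let $m(s)$ be the minimum of $\langle p,\dot\ell(s)\rangle$, where
$p=(p_u,p_v)$, over the points of $\Upsilon$ above $\ell(s)$. This function is
bounded and lower semicontinuous. We claim that its integral is positive.

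Over a point $(-5,v)$ with $|v|<5$ there are three parameter values
$t_1<t_2<t_3$. Their sum is zero, whence $t_2^2<\min(t_1^2,t_3^2)$. The curve
$\tilde\ell$ runs upwards along the first and third branches, and downwards
along the second. As $p_v=-t^2$, the segment contributes
$\int(-t_1^2+t_2^2-t_3^2)\,dv$ to the integral over $\tilde\ell$, and
$-\int\max(t_1^2,t_3^2)\,dv$ to the integral of $m$. The rest of $\ell$
contributes equally to both. Subtracting, we find
\[ \int_0^{2\pi}m(s)\,ds=\int_{-5}^5\big(\min(t_1^2,t_3^2)-t_2^2\big)\,dv>0 \;, \]
as claimed.

Since $m$ is an increasing limit of continuous functions, there is a smooth
periodic function $\sigma<m$ with zero integral. Choose a smooth function $S$
on $\R^2$ with $\frac{d}{ds}S(\ell(s))=\sigma(s)$. Choose also global smooth
coordinates $\hat q$ on the $(u,v)$--plane, with the same origin, in which
$\ell(s)=(\cos s,\sin s)$. Let $\hat p$ denote the components of the covector
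$p-dS$ in these coordinates. Then $(\hat q,\hat p)$ are symplectic coordinates
on $\R^4$. The angular momentum
\[ J_0=\hat q_1\hat p_2-\hat q_2\hat p_1 \]
vanishes on $\{u=v=0\}$. At the points of $\Upsilon$ above $\ell(s)$ it is at
least $m(s)-\sigma(s)>0$. By properness, there are $a,\rho>0$ such that $J_0>a$
on $\Upsilon\cap\{1\leq|\hat q|\leq1+\rho\}$, and $|\hat p|$ is bounded by some
$T$ on $\Upsilon\cap\{|\hat q|\leq1+\rho\}$.

Put $J=J_0/a$ and $G=\chi_1(|\hat q|)\,\chi_2(|\hat p|)$, where
$\chi_1,\chi_2\geq0$ are smooth, $\chi_1$ equals $1$ on $[0,1]$ and vanishes
beyond $1+\rho$, and $\chi_2$ equals $1$ on $[0,T+1]$ and has compact support.
The function $G$ is rotation invariant, so it commutes with $J$. Finally,
$\Upsilon\cap\supp dG\subset\{1\leq|\hat q|\leq1+\rho\}$, and on this part of
$\Upsilon$ we have $J>1$. The lemma follows, and with it Theorem~\ref{merge}.
\end{proof}

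\end{document}
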